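\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
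\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{questionA}{Question A}
\newtheorem*{questionB}{Question B}

\begin{document}
\title[Integral points on conics and ambiguous ideals]{On the integral Hasse principle for $ax^2-by^2=1$ and ambiguous ideals of real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the pairs of squarefree integers $1\leq a,b\leq H$ for which $ax^2-by^2=1$ has a solution in integers. Their number is asymptotic to $5\pi^{-3}H^2/\log H$, which is exactly half the number of pairs for which there are integral solutions everywhere locally.

As an application, we show that the factorization of $d$ provided by the fundamental unit of $\QQ(\sqrt d)$ follows the arcsine law, and that the period of the continued fraction of $\sqrt d$ is divisible by $4$ for half of all squarefree $d$. The results are unconditional. They rest on an analysis of $2$-power descents of every order.
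\end{abstract}

\maketitle

\section{Introduction}

This article deals with two classical problems, which are closely connected.
\begin{enumerate}
\item How often does an affine conic with integral points everywhere locally have a global integral point?
\item Which product of ramified primes in a real quadratic field is principal?
\end{enumerate}
We study the first problem for Legendre's equations
\begin{equation}\label{E:conic}
ax^2-by^2=n,\qquad n\in\{1,2\}.
\end{equation}
Unless stated otherwise, $a$ and $b$ are coprime positive squarefree integers, and both are odd if $n=2$. We call \eqref{E:conic} \emph{soluble} if it has a solution over $\ZZ$ and \emph{locally soluble} if it has one over every $\ZZ_p$.

A result going back to Legendre and Dirichlet (see \cite{Lem}) says that for each squarefree $d>1$, exactly one of the equations \eqref{E:conic} with $ab=d$ is soluble, apart from Pell's equation $x^2-dy^2=1$. For $d=34$ it is $2x^2-17y^2=1$. Hence $17x^2-2y^2=1$ is insoluble, although it is locally soluble.

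\begin{questionA}
How many of the equations \eqref{E:conic} with $a\leq A$ and $b\leq B$ are soluble, and what proportion of the locally soluble ones do they form?
\end{questionA}

Legendre's result counts the soluble equations with $ab\leq X$. It does not locate them under the hyperbola, so it does not even give the order of magnitude in Question~A. Koymans and Pagano \cite{KPconics,KPpell} have treated certain one-parameter families in which one coefficient is fixed (see Section~\ref{S:related}). To our knowledge, no asymptotic formula was known when both coefficients vary.

Let $N_n(A,B)$ and $N_n^\loc(A,B)$ be the numbers of soluble and of locally soluble equations \eqref{E:conic} with $a\leq A$ and $b\leq B$. We put
\[\Phi=\frac{AB}{\sqrt{\log A\log B}}.\]

\begin{theoremA}
Fix $0<\vartheta\leq 1$. As $H\to\infty$ we have, uniformly for $H^\vartheta\leq A,B\leq H$,
\begin{align}
\label{E:local} N_1^\loc(A,B)&\sim\frac{10}{\pi^3}\Phi,& N_2^\loc(A,B)&\sim\frac{2}{\pi^3}\Phi,\\
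\label{E:global} N_1(A,B)&\sim\frac{5}{\pi^3}\Phi,& N_2(A,B)&\sim\frac{1}{\pi^3}\Phi.
\end{align}
In particular, the proportion of locally soluble equations that are soluble tends to $\frac12$.
\end{theoremA}

The local count \eqref{E:local} is within reach of known methods \cite{FI}. The new statement is \eqref{E:global}.

For the second problem, we write $a_d$ for the coefficient $a$ of the soluble equation that Legendre's result attaches to $d$. Up to a factor $2$, it is the norm of the unique nonempty product of distinct ramified primes of $\QQ(\sqrt d)$ that has a totally positive generator.

\begin{questionB}
How is the size of $a_d$ distributed as $d$ varies?
\end{questionB}

The answer is the law that also governs a randomly chosen divisor of $d$. All densities below are natural densities relative to the positive squarefree integers.

\begin{theoremB}
For $0\leq\alpha\leq1$, the squarefree $d$ with $a_d\leq d^\alpha$ have density $\frac{2}{\pi}\arcsin\sqrt\alpha$.
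\end{theoremB}

\begin{corollary}\label{C:period}
The squarefree $d$ for which the period of the continued fraction of $\sqrt d$ is divisible by $4$ have density $\frac12$. So do those for which it is congruent to $2$ modulo $4$.
\end{corollary}

Section~\ref{S:implications} deduces these two statements from Theorem~A, whose proof takes up Sections~\ref{S:prelim}--\ref{S:higher}.

\section{Implications}\label{S:implications}

\begin{proof}[Proof of Theorem B]
Fix $0<\alpha<\beta<1$ and a small $\eta>0$, and let $X^\alpha\leq A\leq X^\beta$. By \eqref{E:global}, the number of soluble equations \eqref{E:conic} with $A<a\leq(1+\eta)A$ and $ab\leq X$ is
\[\bigl(1+O(\eta)+o(1)\bigr)\frac{6}{\pi^3}\,\frac{\eta X}{\sqrt{\log A\,\log(X/A)}}.\]
We sum over a geometric progression of values $A$, and let first $X\to\infty$ and then $\eta\to0$. This shows that the number of squarefree $d\leq X$ with $X^\alpha<a_d\leq X^\beta$ is asymptotic to
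\[\frac{6X}{\pi^2}\cdot\frac1\pi\int_\alpha^\beta\frac{dt}{\sqrt{t(1-t)}}.\]
As $\alpha\to0$ and $\beta\to1$ this accounts for all of the $(6/\pi^2+o(1))X$ squarefree integers, so no mass is left at the endpoints. The theorem follows, because $\log d\sim\log X$ for all but $o(X)$ of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:period}]
If the period is odd then $x^2-dy^2=-1$ is soluble, so $d$ has no prime factor congruent to $3$ modulo $4$. Such $d$ have density $0$.

Suppose that the period is $2m$ and let $(P+\sqrt d)/Q$ be the $m$-th complete quotient. It is classical \cite{Per} that $0<P<\sqrt d$, that $Q>1$ divides both $2P$ and $d-P^2$, and that $x^2-dy^2=(-1)^mQ$ is soluble. As $d$ is squarefree, $Q$ is a squarefree divisor of $2d$. Put $g=\gcd(Q,d)$ and $n=Q/g$. Then $g$ divides $P$, so $g<\sqrt d$, and the equation
\[gx^2-(d/g)y^2=(-1)^mn\]
is soluble. Thus $a_d=g<\sqrt d$ if $m$ is even and $a_d=d/g>\sqrt d$ if $m$ is odd. Now take $\alpha=\frac12$ in Theorem~B.
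\end{proof}

Without the squarefree hypothesis we obtain the order of magnitude.

\begin{corollary}\label{C:all}
Among all pairs of integers $1\leq a,b\leq H$, the number for which $ax^2-by^2=1$ is soluble, and the number for which it is locally soluble but not soluble, are both $\asymp H^2/\log H$.
\end{corollary}
\begin{proof}
Theorem~A gives the lower bounds. If the equation with coefficients $as^2,bt^2$ is locally soluble, then so is the one with coefficients $a,b$. The upper bounds follow by summing \eqref{E:local} over $s,t\leq H^{1/4}$, since only $O(H^{7/4})$ pairs have a larger $s$ or $t$.
\end{proof}

\section{Some related results}\label{S:related}

The case $b=n=1$ of \eqref{E:conic} is the negative Pell equation. Stevenhagen \cite{Ste} predicted how often it is soluble, from the hypothesis that all nontrivial locally soluble equations attached to $d$ are equally likely to be the soluble one. Fouvry and Kl\"uners \cite{FKpell} obtained the right order of magnitude, and Koymans and Pagano \cite{KPpell} proved the prediction. This also settles the statistics of the parity of the period of $\sqrt d$.

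The work closest to ours is \cite{KPconics}. There $\ell$ is fixed, with $|\ell|$ a prime congruent to $3$ modulo $4$, and $d$ runs through the squarefree multiples of $\ell$. It is shown that $\ell$ is the norm of an integer of $\QQ(\sqrt d)$ for half of those $d$ for which it is the norm of a field element. The constant $\frac12$ in Theorem~A comes from the same identity \eqref{E:half}. In both \cite{KPconics} and \cite{KPpell} the relevant $d$ have density $0$, so these results do not bear on Question~B. Our main task is to prove Stevenhagen's hypothesis for a typical factorization of $d$.

The first descent is described by R\'edei's matrix, whose statistics were studied by Gerth \cite{Ger} and by Fouvry and Kl\"uners \cite{FK4}. No bounded number of descents suffices for an asymptotic formula. The means to handle all of them at once are due to Smith \cite{Smi}, whose strategy we follow, as do \cite{KPconics,KPpell}. Section~\ref{S:comparison} says what we borrow and what we do differently.

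Higher degrees are expected to behave quite differently. Assuming the $abc$ conjecture, Dietmann and Marmon \cite{DM} show that for $k\geq3$ almost all locally soluble equations $ax^k+by^k=1$ are insoluble.

\section{Preliminaries}\label{S:prelim}

We write $\omega(m)$ for the number of prime factors of $m$, and $\PP$ and $\EE$ for probability and average. The letter $\kappa$ denotes a positive constant, which may change between occurrences. We use the following standard estimates.

\begin{enumerate}[({A}1)]
\item (\cite[Lemma~2]{FI}) If $|\alpha_p|,|\beta_q|\leq1$ and $p\leq x$, $q\leq y$ run over odd primes, then
\[\sum_{p,q}\alpha_p\beta_q\leg pq\ll(xy^{5/6}+x^{5/6}y)(\log 3xy)^{7/6}.\]
\item (\cite[\S\S14, 20, 21]{Dav}) Among the primitive quadratic characters $\chi$ of conductor at most $Q$, at most one has an $L$-function with a real zero exceeding $1-\kappa/\log Q$. We call it \emph{$Q$-exceptional}. Its conductor is $\gg_C(\log Q)^C$ for every $C$. The other characters satisfy $\sum_{p\leq x}\chi(p)\ll x\exp(-\kappa\sqrt{\log x})$ for $\log x\geq(\log Q)^2$.
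\item (\cite[Theorem~1.3]{LO}, \cite[Theorem~3]{Sta}) Let $E/\QQ$ be Galois of degree $m>1$ and absolute discriminant $d_E$, and let $\log x\geq10m(\log d_E)^2$. The number of unramified $p\leq x$ with Frobenius in a conjugacy class $C$ is
\[\frac{|C|}{m}\mathrm{Li}(x)+O\Bigl(x^\beta+x\exp\bigl(-\kappa\sqrt{(\log x)/m}\bigr)\Bigr).\]
The term $x^\beta$ is present only if $\zeta_E$ has a real zero $\beta\geq1-(4\log d_E)^{-1}$. Such a zero belongs to the zeta function of a quadratic subfield of $E$.
\item (\cite[Theorem~01]{HT}) If $f$ is multiplicative and $0\leq f\leq2$ on prime powers, then
\[\sum_{m\leq x}f(m)\ll\frac{x}{\log x}\exp\Bigl(\sum_{p\leq x}\frac{f(p)}p\Bigr).\]
\end{enumerate}

\begin{lemma}\label{L:weight}
As $A,B\to\infty$, the sum $S(A,B)$ of $2^{-\omega(ab)}$ over odd coprime squarefree $a\leq A$ and $b\leq B$ is asymptotic to $4\pi^{-3}\Phi$.
\end{lemma}
\begin{proof}
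We have $\prod_{p>2}(1+\frac12p^{-s}+\frac12p^{-t})=\zeta(s)^{1/2}\zeta(t)^{1/2}G(s,t)$, where the Dirichlet series $G$ converges absolutely for $\Re s,\Re t>\frac12$ and $G(1,1)=\frac12\prod_{p>2}(1-p^{-2})=4/\pi^2$. By the Selberg--Delange theorem, the coefficients of $\zeta^{1/2}$ up to $x$ have sum asymptotic to $x/\sqrt{\pi\log x}$. Convolution gives $S(A,B)\sim G(1,1)\Phi/\pi$.
\end{proof}

The next lemma is the iterated Cauchy--Schwarz inequality of Babai--Nisan--Szegedy \cite{BNS}, known from the theory of Gowers box norms. We need a version that records some side conditions.

\begin{lemma}\label{L:box}
Let $Y_1,\ldots,Y_m,Z$ be finite sets. Let $f,f_1,\ldots,f_m$ be complex functions of $(y_1,\ldots,y_m,z)$, bounded by $1$, with $f_h$ independent of $y_h$. For each nonempty $S\subset\{1,\ldots,m\}$, let $g_S$ be an $\FF_2$-valued function of $(y_h)_{h\in S}$ and $z$. Then
\[\bigl|\EE\,ff_1\cdots f_m\bigr|^{2^m}\ll_m
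\EE_{y^0,y^1,z}\prod_S 1\Bigl[\sum_{o\in\{0,1\}^S}g_S(y^o,z)=0\Bigr]\prod_{o\in\{0,1\}^m}\mathcal C^{|o|}f(y^o,z),\]
where $y^o=(y_h^{o_h})_h$ and $\mathcal C$ is complex conjugation.
\end{lemma}
\begin{proof}
Let $I_h$ be the product of the displayed indicators over $S\subset\{1,\ldots,h\}$, and put
\[\Sigma_h=\EE\,I_h\prod_{o\in\{0,1\}^h}\mathcal C^{|o|}(ff_{h+1}\cdots f_m)(y_1^{o_1},\ldots,y_h^{o_h},y_{h+1},\ldots,y_m,z).\]
It suffices to show that $|\Sigma_{h-1}|^2\ll_m\Sigma_h$. In $\Sigma_{h-1}$ we average over $y_h$ first. Neither $I_{h-1}$ nor the factors $f_h$ involve $y_h$. We bound the latter by $1$ and keep the former as a weight. Next we split the range of $y_h$ into $O_m(1)$ classes, according to the values of the sums $\sum_{o\in\{0,1\}^{S\setminus\{h\}}}g_S$ for all $S$ with largest element $h$. Cauchy--Schwarz bounds $|\Sigma_{h-1}|^2$ by a constant times an average over pairs $y_h^0,y_h^1$ lying in the same class, and this average is $\Sigma_h$.
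\end{proof}

\section{Solubility and a $2$-adic matrix}\label{S:matrix}

Let $d=2^ep_1\cdots p_r>1$ be squarefree, with odd primes $p_1<\cdots<p_r$. Let $K=\QQ(\sqrt d)$ and let $P$ be its set of ramified primes. The discriminant of $K$ is a product $\prod_{p\in P}p^*$ of prime discriminants. The \emph{type} of $d$ is $2^*\in\{-4,8,-8\}$ if $2\in P$, and is $1$ otherwise.

We identify the set $\calD$ of products of distinct primes in $P$ with $\FF_2^P$. Coordinate $i\geq1$ belongs to $p_i$. Coordinate $0$ belongs to $2$, and is read as zero if $2\notin P$. We write $\one$ for the vector in $\FF_2^P$ or $\ZZ_2^P$ with all entries $1$.

Each $u\in\calD$ is the norm of a unique ideal of $\calO_K$. By genus theory, the resulting homomorphism from $\calD$ to the narrow class group has a kernel of order $2$. We call its nontrivial element $c_d$.

\begin{lemma}\label{L:criterion}
Let $d=ab>1$ and $c=na$. Equation \eqref{E:conic} is locally soluble if and only if $c\in\calD$ and the Hilbert symbols $(c,d)_{p_i}$ are trivial for $1\leq i\leq r$. It is soluble if and only if $c=1$ or $c=c_d$.
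\end{lemma}
\begin{proof}
Since $a$ is squarefree and divides $d$, any solution of $x^2-dy^2=c$ has $a\mid x$. So \eqref{E:conic} is soluble over $\ZZ$ or $\ZZ_p$ exactly when $c$ is a norm from $\ZZ[\sqrt d]$ or $\ZZ[\sqrt d]\otimes\ZZ_p$. If $c\notin\calD$ then $d\equiv1$ and $c\equiv2\pmod4$, and there is no solution modulo $4$.

Let $c\in\calD$. We may replace $\ZZ[\sqrt d]$ by $\calO_K$. Indeed, suppose that $d\equiv1\pmod4$ and that $\alpha$ in $\calO_K$ or $\calO_K\otimes\ZZ_2$ has norm $c$. Then $\alpha^2/c$ is a unit, and $\alpha^3/c$ has norm $c$ and is congruent to $1$ modulo $2$.

Now $c$ is a norm from $\calO_K$ if and only if the ideal of norm $c$ is principal in the narrow sense. It is a norm from $\calO_K\otimes\ZZ_p$ if and only if $(c,d)_p=1$, because either $p$ ramifies or $c$ is a unit at $p$. This symbol is trivial at infinity and at odd $p\nmid d$, so the condition at $2$ follows from the others by the product formula.
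\end{proof}

Define the \emph{symbols} $\varepsilon_i,\delta_i,\gamma_{ij}\in\FF_2$, for distinct $i,j\geq1$, by
\[\leg{-1}{p_i}=(-1)^{\varepsilon_i},\qquad\leg{2}{p_i}=(-1)^{\delta_i},\qquad\leg{p_j}{p_i}=(-1)^{\gamma_{ij}}.\]
Then $\gamma_{ij}+\gamma_{ji}=\varepsilon_i\varepsilon_j$. The type is determined by $e$ and $\bar\varepsilon=\sum_i\varepsilon_i$. For $u\mid 2d$ squarefree we have $(u,d)_{p_j}=(-1)^{h_j(u)}$, where
\begin{equation}\label{E:h}
h_j(u)=\sum_{i\geq1,\,i\neq j}\gamma_{ji}(u_i+u_j)+\delta_j(u_0+eu_j)+\varepsilon_ju_j.
\end{equation}

We next describe $c_d$ by a matrix over $\ZZ_2$. It is an arithmetic Alexander matrix in the sense of Morishita \cite{Mor}. What matters to us is that all choices are made once, independently of $d$.

Fix a type and a bound $H$. Let $\calP$ consist of the odd primes up to $H$, together with $2$ if the type is not $1$. Let $\Omega$ be the maximal pro-$2$ extension of $\QQ$ that is unramified at all finite primes outside $\calP$ and whose localizations at each $p\in\calP$ lie in $\QQ_p^\nr(\sqrt{p^*})$. For $p\in\calP$ choose a decomposition group. In it, choose a Frobenius element $\sigma_p$ and an inertia element $\tau_p$ that moves $\sqrt{p^*}$. These two elements identify the Galois group of $\QQ_p^\nr(\sqrt{p^*})/\QQ_p$ with $\hat\ZZ\times\ZZ/2$.

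Every quadratic field is ramified at a finite prime, so the $\tau_p$ generate $\Gal(\Omega/\QQ)$. Let $F$ be the free pro-$2$ group on letters $t_p$ with $p\in\calP$, mapping onto $\Gal(\Omega/\QQ)$ by $t_p\mapsto\tau_p$. We choose a preimage $s_p\in F$ of each $\sigma_p$. The Magnus expansion $t_p\mapsto1+T_p$, in noncommuting variables, defines coefficients $\mu\in\ZZ_2$ by
\[g\mapsto 1+\sum_{m\geq1}\ \sum_{\ell_1,\ldots,\ell_m\in\calP}\mu(\ell_1,\ldots,\ell_m;g)\,T_{\ell_1}\cdots T_{\ell_m}\qquad(g\in F).\]
For $P\subset\calP$ we define the matrix $M=(M_{pq})_{p,q\in P}$ by the condition $M\one=0$ and
\begin{equation}\label{E:M}
M_{pq}=\sum_{m\geq0}(-2)^m\sum_{\ell_1,\ldots,\ell_m\in P}\mu(\ell_1,\ldots,\ell_m,q;s_p)\qquad(p\neq q).
\end{equation}

\begin{lemma}\label{L:kernel}
Suppose that $d$ has the chosen type and that its set of ramified primes is $P\subset\calP$. Then there is a row vector $\lambda\in\ZZ_2^P$ with $\lambda M=0$ that reduces to $c_d$ modulo $2$.
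\end{lemma}
\begin{proof}
Let $\chi\colon F\to\{\pm1\}$ be the character of $K$, so that $\chi(t_p)=-1$ exactly for $p\in P$. For $q\in P$, let $D_q\colon F\to\ZZ_2(\chi)$ be the cocycle with $D_q(t_q)=1$ that vanishes on the other generators. Substituting the representation $\left(\begin{smallmatrix}\chi&D_q\\0&1\end{smallmatrix}\right)$ into the Magnus expansion gives $D_q(s_p)=M_{pq}$ for $p\neq q$. Let $s_p'$ be whichever of $s_p$ and $s_pt_p$ lies in the kernel of $\chi$. Since $\sum_qD_q=(1-\chi)/2$, we have $D_q(s'_p)=M_{pq}$ for all $p,q\in P$.

The narrow $2$-class field of $K$ is contained in $\Omega$. Its Galois group over $\QQ$ is $C\rtimes\{\pm1\}$, where $C$ is the narrow $2$-class group. The map from $F$ to this group has the form $(\psi,\chi)$ with $\psi$ a cocycle, and comparison on generators gives $\psi=\sum_{q\in P}D_q\cdot\psi(t_q)$. The image of $s_p'$ is the Artin symbol of the prime $\fp$ of $K$ above $p$. Therefore
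\[[\fp]=\sum_{q\in P}M_{pq}\,\psi(t_q)\quad\text{in }C.\]
As $M$ is singular, some $\lambda\not\equiv0\pmod2$ satisfies $\lambda M=0$. Then $\sum_p\lambda_p[\fp]=0$, so $\lambda$ reduces to $c_d$.
\end{proof}

For $k\geq1$ we define subspaces of $\FF_2^P$ by
\[V_k=\{\hat u\bmod2:\hat uM\equiv0\bmod2^k\},\qquad W_k=\{\hat w\bmod2:M\hat w\equiv0\bmod2^k\}.\]
They depend only on $M\bmod2^k$, and we have $c_d\in V_k$ and $\one\in W_k$ for all $k$. With lifts $\hat u,\hat w$ as in the definition, there is a well-defined pairing
\begin{equation}\label{E:pairing}
V_k\times W_k/\langle\one\rangle\to\FF_2,\qquad(u,w)\mapsto2^{-k}\hat uM\hat w\bmod2.
\end{equation}
The Smith normal form of $M$ shows that $\dim V_k=\dim W_k$ and that the left kernel of \eqref{E:pairing} is $V_{k+1}$.

We abbreviate $V=V_1$ and $W=W_1$. The character of $\QQ(\sqrt{q^*})$ is $(-1)^{\mu(q;\cdot)}$, so $M\bmod2$ is R\'edei's matrix. In terms of indices, for distinct $i,j\geq1$ we have
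\[M_{ij}\equiv\gamma_{ji},\qquad M_{0j}\equiv\delta_j,\qquad M_{j0}\equiv\bar\varepsilon\varepsilon_j+e\delta_j\pmod 2.\]
It follows that entry $j$ of $uM$ is $h_j(u)$. The entries of $uM$ sum to zero, so $V$ is the common kernel of $h_1,\ldots,h_r$. Thus \eqref{E:conic} is locally soluble if and only if $c\in V$. Similarly, each $w\in W$ satisfies
\begin{equation}\label{E:g}
\sum_{i\geq1,\,i\neq j}(\gamma_{ji}+\varepsilon_i\varepsilon_j)(w_i+w_j)+(\bar\varepsilon\varepsilon_j+e\delta_j)(w_0+w_j)=0\qquad(1\leq j\leq r).
\end{equation}

Finally, we need to recognize Galois representations among the representations of $F$. The following is a variant of Koch's presentation \cite{Koch}, with the usual proof.

\begin{lemma}\label{L:lift}
Let $\rho$ be a continuous homomorphism from $F$ onto a finite $2$-group $U$. Suppose that $\rho(t_p)^2=1$ and that $\rho(t_p)$ commutes with $\rho(s_p)$, for all $p\in\calP$. Then $\rho$ factors through $\Gal(\Omega/\QQ)$.
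\end{lemma}
\begin{proof}
Let $Z\subset U$ be central of order $2$. By induction, $\rho\bmod Z$ comes from a homomorphism $\bar\rho\colon G_\QQ\to U/Z$ that factors through $\Gal(\Omega/\QQ)$. For $p\in\calP$, the hypothesis provides a local lift $\rho_p\colon G_{\QQ_p}\to\hat\ZZ\times\ZZ/2\to U$ with $\sigma_p\mapsto\rho(s_p)$ and $\tau_p\mapsto\rho(t_p)$. For $p\notin\calP$ we choose an unramified lift $\rho_p$.

The obstruction to lifting $\bar\rho$ lies in $\mathrm{Br}(\QQ)[2]$ and vanishes at all finite places, so it vanishes. A global lift differs from $\rho_p$ by a character $\psi_p\colon G_{\QQ_p}\to Z$, which is unramified for almost all $p$. There is a character $G_\QQ\to Z$ that agrees with every $\psi_p$ on inertia. After twisting by it, the lift factors through $\Gal(\Omega/\QQ)$ and sends each $\tau_p$ to $\rho(t_p)$. Hence it induces $\rho$.
\end{proof}

\section{Grids of primes}\label{S:grids}

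From now on $n$ and $\vartheta$ are fixed, $H$ is large and $H^\vartheta\leq A,B\leq H$. Thus $\Phi\asymp AB/\log H$. We put
\[L=\log\log H,\qquad z=\exp(L^4),\qquad\varrho=1+(\log H)^{-5}.\]
A \emph{block} is either a singleton $\{p\}$ with $p\leq z$ an odd prime, which we call \emph{frozen}, or the set of primes in an interval $(z\varrho^m,z\varrho^{m+1}]$ with $m\geq0$. By the prime number theorem, a block of the second kind with endpoint $x\leq2H$ has $\gg x(\log H)^{-6}$ elements.

A \emph{grid} is a product $X=X_1\times\cdots\times X_r$ of distinct blocks in increasing order, together with $v\in\{0,1\}^r$ and exponents $e',e''\geq0$ with $e=e'+e''\leq1$. If $n=2$ we require $e=0$. A point $(p_1,\ldots,p_r)\in X$ represents the pair
\[a=2^{e'}\prod_ip_i^{v_i},\qquad b=2^{e''}\prod_ip_i^{1-v_i}.\]
No pair lies in two grids. We keep the notation $d=ab$ and $c=na$. As a vector, $c$ is constant on a grid, with $c_i=v_i$ for $i\geq1$.

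An index $i\geq 1$ is \emph{large} if the primes in $X_i$ exceed $\exp(L^{12})$ and is \emph{small} otherwise. A large index is \emph{middle} if these primes are at most $\exp((\log H)^{1/4})$, and is \emph{high} if they exceed $\exp((\log H)^{3/4})$. If there is an $\exp(L^6)$-exceptional character, we write $D_0$ for the odd part of its conductor. By (A2) we have $D_0\geq L^{100}$.

\begin{definition}
A grid is \emph{admissible} if $r\leq10L$, all its points satisfy $a\leq A$ and $b\leq B$, the vector $v$ takes both values on large indices, and $D_0$ (if it exists) does not divide the product of the frozen primes.

An admissible grid is \emph{typical} if it has at most $\sqrt L$ small indices, and if for each value of $v$ the numbers of middle and of high indices with that value are both within $L^{2/3}$ of $L/8$.
\end{definition}

\begin{lemma}\label{L:discard}
The pairs with $a\leq A$ and $b\leq B$ that lie in no admissible grid contribute $o(\Phi)$ to $N_n^\loc(A,B)$. Those that lie in no typical grid contribute $o(\Phi)$ to $\sum2^{-\omega(ab)}$.
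\end{lemma}
\begin{proof}
We first discard some sets of $o(\Phi)$ pairs. Summing $AB/pq$ shows that $O(ABL(\log H)^{-5})$ pairs have two prime factors $p,q$ in one block. The number with $\omega(ab)>10L$ is $\ll2^{-10L}AB(\log H)^2$, by (A4) applied to $2^\omega$. If one of the remaining pairs lies in a grid that leaves the box, then $a>A\varrho^{-10L}$ or $b>B\varrho^{-10L}$, which happens $O(ABL(\log H)^{-5})$ times. If $v$ misses a value on the large indices, then $a$ or $b$ is at most $\exp(O(L^{13}))$.

Now consider a grid that fails only the condition on $D_0$, and let $r'$ be its number of non-frozen indices. We detect the conditions $h_i(c)=0$ at these indices with the characters $(-1)^{\sum\xi_ih_i(c)}$. The coefficient of $\gamma_{ij}$ in the exponent is $(\xi_i+\xi_j)(v_i+v_j)$. Unless $\xi$ is constant, this is nonzero for some non-frozen $i,j$. In that case we fix the other primes and the classes of $p_i,p_j$ modulo $4$, and (A1) shows that the average of the character is $O(\exp(-L^3))$. So a proportion $O(2^{-r'})$ of the grid is locally soluble. We apply (A4) with $f(p)=1$ for $p\leq z$ and $f(p)=\frac12$ for $p>z$. It shows that these grids contribute
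\[\ll\sum_{D_1D_2=D_0}\frac{A}{D_1}\frac{B}{D_2}\frac{\log z}{\log H}\ll\Phi L^4D_0^{-1/2}=o(\Phi)\]
to either count.

Finally, let $\omega_\calQ$ count the prime factors in a set $\calQ$. For $\frac12\leq y\leq2$, (A4) gives
\[\sum_{a\leq A}2^{-\omega(a)}y^{\omega_\calQ(a)}\ll\frac{A}{\sqrt{\log A}}\exp\Bigl(\frac{y-1}2\sum_{p\in\calQ,\,p\leq A}\frac1p\Bigr),\]
and likewise for $b$. The inner sum is $L/4+O(\log L)$ for the middle and for the high primes, and is $O(\log L)$ for the small ones. Markov's inequality, with $y=1\pm L^{-1/2}$ and $y=2$ respectively, finishes the proof.
\end{proof}

Let $\PP$ be the uniform measure on an admissible grid. We call the symbols $\varepsilon_j,\delta_j,\gamma_{ij}$ with $j$ large and $i<j$ \emph{free}. Together with the small primes they determine all the symbols. Let $\PP_*$ be the law on symbols obtained by drawing the small primes from the grid and then choosing the free symbols uniformly and independently.

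\begin{lemma}\label{L:model}
For each event $\calE$ defined in terms of the symbols, we have $\PP(\calE)=\PP_*(\calE)+O(\exp(-L^3/2))$.
\end{lemma}
\begin{proof}
Expand the indicator of $\calE$ in the $\exp(O(L^2))$ characters of the free symbols. The coefficients are functions of the small primes, bounded by $1$, and the trivial character gives $\PP_*(\calE)$. We claim that each other term has average $O(\exp(-L^3))$.

If the character involves some $\gamma_{ij}$ with $i$ not frozen, we fix all primes except $p_i,p_j$. The coefficient does not depend on $p_j$, so (A1) gives the bound $O((\log H)^{14}z^{-1/6})$. Otherwise, we pick a large $j$ that occurs in the character and fix all primes except $p_j$. What remains is a quadratic Dirichlet character in $p_j$, whose conductor divides $8$ times the product of the frozen primes. This conductor is at most $\exp(L^6)$ and the character is not exceptional, so (A2) applies.
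\end{proof}

\section{The first descent}\label{S:first}

Fix an admissible grid and a type that is compatible with $e$ and has $c\in\calD$. For $n=1$ the possible types are $1,-4$ if $e=0$ and $\pm8$ if $e=1$. For $n=2$ the only one is $-4$. Let $\calT$ be the event that $d$ has this type. It prescribes $\bar\varepsilon$, so $\PP_*(\calT)=\frac12$. We write $\PP_\calT$ for $\PP_*$ conditioned on $\calT$.

The \emph{pattern} of vectors $u^1,\ldots,u^m$ at an index $i$ is $\pi_i=(u_i^1,\ldots,u_i^m)\in\FF_2^m$.

\begin{lemma}\label{L:exact}
If $u^1,\ldots,u^m\in\calD$ take every pattern at some large index, then
\[\PP_\calT(u^1,\ldots,u^m\in V)=(2/|\calD|)^m.\]
\end{lemma}
\begin{proof}
The probability is $2^{-rm}\sum_\xi\EE(-1)^{\Lambda}$, where $\xi$ runs over $(\FF_2^m)^r$ and
\[\Lambda=\sum_{i=1}^r\bigl\langle\xi_i,(h_i(u^1),\ldots,h_i(u^m))\bigr\rangle.\]
For $i<j$, the coefficient of $\gamma_{ij}$ in $\Lambda$ is $\langle\xi_i+\xi_j,\pi_i+\pi_j\rangle$. The average vanishes unless this is zero whenever $i$ or $j$ is large, so assume that it is.

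Let $\xi_*$ be the value of $\xi$ at a large index with pattern $0$. Then $\langle\xi_j+\xi_*,\pi_j\rangle=0$ for all $j$. Hence $\langle\xi_j+\xi_*,\pi_i\rangle=\langle\xi_i+\xi_*,\pi_j\rangle$ for all $j$ and all large $i$. Letting $\pi_i$ run through a basis, we find that $\xi_j=\xi_*+S\pi_j$ for a matrix $S$, which is alternating because every pattern occurs. Choose a quadratic form $Q$ with polar form $S$ and put $\bar\pi=\sum_i\varepsilon_i\pi_i$. All $\gamma_{ij}$ now cancel, and \eqref{E:h} gives
\[\Lambda=\bar\varepsilon\langle\xi_*,\bar\pi\rangle+Q(\bar\pi)+\sum_i\varepsilon_iQ(\pi_i)+\sum_i\delta_i\langle\xi_i,\pi_0+e\pi_i\rangle.\]

Suppose that $\langle S\pi,\pi'\rangle=1$ for some $\pi,\pi'$. Changing $\varepsilon_i$ at four large indices with patterns $0,\pi,\pi',\pi+\pi'$ preserves $\bar\varepsilon$ and $\bar\pi$ and changes $\Lambda$. So the average vanishes unless $S=0$.

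Let $S=0$ and $\xi_*\neq0$. If $e=1$, some free $\delta_i$ has a nonzero coefficient. For type $-4$ we have $\bar\varepsilon=1$, and we change $\varepsilon_i$ at two large indices where $\langle\xi_*,\pi_i\rangle$ takes different values. In these cases only $\xi=0$ contributes, and $|\calD|=2^{r+1}$. For type $1$ we have $\bar\varepsilon=e=0$ and $\pi_0=0$. Then each of the $2^m$ values of $\xi_*$ contributes $1$, and $|\calD|=2^r$.
\end{proof}

\begin{proof}[Proof of \eqref{E:local}]
Lemmas~\ref{L:model} and \ref{L:exact} give, on every admissible grid,
\begin{equation}\label{E:gridlocal}
\PP(\calT,\ c\in V)=(1+o(1))/|\calD|.
\end{equation}
We sum over the types and use Lemma~\ref{L:discard}. Up to $o(\Phi)$, we obtain
\[N_1^\loc=\tfrac32S(A,B)+S(A/2,B)+S(A,B/2),\qquad N_2^\loc=\tfrac12S(A,B).\]
Now apply Lemma~\ref{L:weight}.
\end{proof}

By \eqref{E:gridlocal} and Lemma~\ref{L:discard}, all but $o(\Phi)$ locally soluble pairs lie in typical grids. \emph{From now on the grid is typical.}

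A vector $u$ is \emph{flat} if it is constant on the large indices. It is \emph{balanced} if $|\sum_{i\in I}(-1)^{u_i}|\leq L^{4/5}$, both when $I$ is the set of middle indices and when it is the set of high ones. The vector $c$ is balanced. By Hoeffding's inequality, the proportion of unbalanced vectors is $O(\exp(-L^{3/5}/20))$. If all nontrivial linear combinations of $u^1,\ldots,u^m$ are balanced, then by orthogonality
\begin{equation}\label{E:patterns}
\text{each pattern occurs at $\gg_mL$ middle indices and at $\gg_mL$ high indices.}
\end{equation}
We say that $M\bmod2$ is \emph{good} if $u+w$ is balanced for all $(u,w)\in V\times W$ other than the \emph{trivial} pairs $(0,0)$ and $(0,\one)$. Otherwise it is \emph{bad}.

\begin{lemma}\label{L:crude}
Suppose that no nontrivial linear combination of $u^1,\ldots,u^m$ is flat, and assign one of the spaces $V,W$ to each of these vectors. Condition on all symbols except the $\gamma_{ij}$ with both $i$ and $j$ large. Then the $\PP_\calT$-probability that each vector lies in its assigned space is at most $2^{-mr}\exp(O_m(\sqrt L))$.
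\end{lemma}
\begin{proof}
Choose a set $J$ of $m+1$ large indices with affinely independent patterns. For each large $j\notin J$, formulas \eqref{E:h} and \eqref{E:g} give $m$ equations. In these, the symbols linking $j$ to the indices $i\in J$ have coefficient vectors $\pi_i+\pi_j$, which span $\FF_2^m$. These symbols do not occur in the equations for any other index outside $J$. So each of the $r-O_m(\sqrt L)$ indices $j$ contributes a factor $2^{-m}$.
\end{proof}

\begin{lemma}\label{L:good}
We have $\PP_\calT(M\text{ is bad}\mid c\in V)\ll\exp(-L^{3/5}/30)$.
\end{lemma}
\begin{proof}
Recall that $\PP_\calT(c\in V)\asymp2^{-r}$. Let $I^+$ and $I^-$ be the sets of large $j$ with $\varepsilon_j=0$ and $\varepsilon_j=1$ respectively. Let $\calE$ be the event that
\begin{enumerate}[(i)]
\item $c$ takes each value at least $L/50$ times on $I^-$, and
\item no nonzero linear form in $\delta_j$ and the $\gamma_{ji}$ with $i$ small, with coefficients independent of $j$, vanishes for all $j\in I^+$.
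\end{enumerate}
There are at most $2^{\sqrt L+1}$ such forms, so $\calE$ fails with probability $O(\exp(-\kappa L))$. It involves only symbols on which Lemma~\ref{L:crude} conditions. Hence a bound of the same shape holds given $c\in V$, and we may assume $\calE$.

Suppose first that $u+w$ is flat for some $(u,w)\in V\times W$. After adding $\one$ to $w$ if necessary, $u$ and $w$ agree on the large indices. Adding $h_j(u)=0$ to \eqref{E:g} gives, for all large $j$,
\[\sum_{i\text{ small}}\gamma_{ji}(u_i+w_i)+\delta_j(u_0+ew_0)+\varepsilon_j\Bigl(u_j+\bar\varepsilon w_0+\sum_{i\geq1}\varepsilon_iw_i\Bigr)=0.\]
By (ii), it follows that
\begin{equation}\label{E:flat}
u_i=w_i\text{ for }i\geq1,\qquad u_0=ew_0,\qquad u\text{ is constant on }I^-.
\end{equation}
Applied with $w\in\{0,\one\}$, this shows that a nonzero flat vector in $V$ must be the vector of $d$. That is excluded because $h_j(d)=\varepsilon_j$. If $u=0$ and $w\neq0$ in \eqref{E:flat}, then the type is $-4$, the vector $w$ is supported at index $0$, and \eqref{E:g} reads $\varepsilon_j=0$. That is excluded too.

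So a nontrivial pair with $u+w$ flat yields a vector $u\in V$ that is constant on $I^-$ and is not flat. By (i), $u+c$ is not flat either, and there are $O(2^{r-L/25})$ such vectors $u$. By Lemma~\ref{L:crude} with $m=2$, the probability that $c$ and one of them lie in $V$ is $O(2^{-r}\exp(-\kappa L))$.

Now suppose that no nontrivial pair has a flat sum, but that some nontrivial pair $(u,w)$ has an unbalanced sum. From the list $c,u,w$ we delete $u$ if $u\in\{0,c\}$, and we delete $w$ if $w\in\{0,\one\}$. As $c$ is balanced, we do not delete both. The remaining $m\in\{2,3\}$ vectors satisfy the hypothesis of Lemma~\ref{L:crude}, and there are $O(2^{(m-1)r}\exp(-L^{3/5}/20))$ choices for them. The lemma follows.
\end{proof}

Put $\eta_j=\prod_{i=1}^j(1-2^{-i})$.

\begin{proposition}\label{P:rank}
For each $j\geq0$ we have, uniformly over typical grids,
\[\PP(\dim V=j+1\mid\calT,\ c\in V)\to2^{-j^2}\eta_\infty\eta_j^{-2},\qquad\PP(M\text{ is good}\mid\calT,\ c\in V)\to1.\]
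\end{proposition}
\begin{proof}
By Lemma~\ref{L:model} we may work with $\PP_\calT$, conditioned on $c\in V$. The second statement is then Lemma~\ref{L:good}.

Fix $m$. The number of tuples $(u^1,\ldots,u^m)$ that together with $c$ span a space of dimension $m'$ modulo flat vectors is at most $2^{(m'-1)r}\exp(O_m(\sqrt L))$. Lemma~\ref{L:crude} therefore gives $\EE|V|^m\leq\exp(O_m(\sqrt L))$. By Cauchy--Schwarz and Lemma~\ref{L:good}, bad matrices contribute $o(1)$ to $\EE|V|^m$.

If $M$ is good, a tuple in $V^m$ is independent modulo $c$ exactly when all nontrivial combinations of $c,u^1,\ldots,u^m$ are balanced. There are $(1-o(1))|\calD|^m$ tuples in $\calD^m$ with the latter property. By \eqref{E:patterns} and Lemma~\ref{L:exact}, each lies in $V^m$ with probability $(2/|\calD|)^m$. Hence the expected number of injective linear maps $\FF_2^m\to V/\langle c\rangle$ tends to $1$ for every $m$. These are the moments of the Cohen--Lenstra rank distribution $2^{-j^2}\eta_\infty\eta_j^{-2}$, and their convergence implies convergence to that distribution \cite{FKmom}.
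\end{proof}

\section{Higher descents}\label{S:higher}

We keep the typical grid and the type, and make the choices of Section~\ref{S:matrix} for this type and for $H$. Formula \eqref{E:M} defines a matrix $M$ at every point of the grid, if we take $P=\{p_1,\ldots,p_r\}$ and adjoin $2$ when the chosen type is not $1$. At the points in $\calT$, this is the matrix of $d$. We label rows and columns by indices.

\begin{proposition}\label{P:key}
Fix $k\geq1$. Let $T$ consist of a high index $i$ and $k+1$ distinct middle indices $j,i_1,\ldots,i_k$. Let $C_{i'j'}$, for all indices $i'\neq j'$, be integers. Suppose that $C_{ij}$ is odd and that every other $C_{i'j'}$ with $i',j'\in T$ is even. Then
\[\EE\ 1_\calT\exp\Bigl(\frac{2\pi\sqrt{-1}}{2^{k+1}}\sum_{i'\neq j'}C_{i'j'}M_{i'j'}\Bigr)\ll_k\exp(-L^3),\]
where the average is over the grid.
\end{proposition}
\begin{proof}
We fix the primes with index outside $T$ and write $p=p_i$, $q=p_j$ and $\ell_h=p_{i_h}$. Put $[k]=\{1,\ldots,k\}$. For $J\subset[k]$ and $g\in F$, let
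\[\phi_J(\ell,q;g)=\sum_{(h_1,\ldots,h_m)}\mu(\ell_{h_1},\ldots,\ell_{h_m},q;g)\bmod2,\]
where the sum is over the orderings of $J$.

Insert \eqref{E:M} into the exponent. Only the terms with $m\leq k$ matter, and each of them depends on at most $m+2$ primes. A term that depends on all of $p,q,\ell_1,\ldots,\ell_k$ has $m=k$ and belongs to an entry with $i',j'\in T$. By the parity hypothesis, it matters only for the entry $(i,j)$. Furthermore, $1_\calT=\frac12(1\pm\prod_{i'}(-1)^{\varepsilon_{i'}})$. So it suffices to bound
\[\Sigma=\EE\ f_0(\ell,q)\,(-1)^{\phi_{[k]}(\ell,q;s_p)}f_1\cdots f_{k+1},\]
where all functions are bounded by $1$, the function $f_h$ is independent of $\ell_h$ for $h\in[k]$, and $f_{k+1}$ is independent of $q$.

The \emph{colour} of $(\ell,q)$ is the list of the values $\mu(\ell_h;s_q)\bmod2$ and $\phi_J(\ell,q;s_{\ell_h})$, for all $h\in[k]$ and all $J$ not containing $h$. There are $O_k(1)$ colours, so we may assume that $f_0$ is supported on one of them.

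We apply Lemma~\ref{L:box} to the variables $(\ell_1,\ldots,\ell_k,q)$, with $p$ as the undoubled variable. We take $g_{\{h\}}=\mu(\ell_h;s_p)\bmod2$ for $h\in[k]$, we take $g_{J\cup\{k+1\}}=\phi_J(\ell,q;s_p)$ for $J\neq[k]$, and we let the other $g_S$ be zero. Call a choice of $\ell_h^0,\ell_h^1$ $(h\in[k])$ and $q^0,q^1$ a \emph{cube}. For a cube, put
\[\alpha_h(g)=\mu(\ell_h^0;g)+\mu(\ell_h^1;g)\bmod 2,\qquad\beta_J(g)=\sum_{o\in\{0,1\}^{J\cup\{k+1\}}}\phi_J(\ell^o,q^o;g).\]
Then $|\Sigma|^{2^{k+1}}$ is bounded by a constant times an average over all cubes, in which a cube counts as zero unless all its vertices have the same colour, and otherwise counts as
\begin{equation}\label{E:inner}
\Bigl|\EE_{p\in X_i}\,1\bigl[\alpha_h(s_p)=0\text{ for all }h,\ \beta_J(s_p)=0\text{ for all }J\neq[k]\bigr]\,(-1)^{\beta_{[k]}(s_p)}\Bigr|.
\end{equation}
The cubes with a repeated prime form a proportion $O(\exp(-L^{11}))$, and we discard them.

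Fix one of the remaining monochromatic cubes. We show that \eqref{E:inner} is a Chebotarev sum. Let $R=\FF_2[x_1,\ldots,x_k]/(x_1^2,\ldots,x_k^2)$ and $x_J=\prod_{h\in J}x_h$. We define a homomorphism $\rho$ from $F$ to the finite $2$-group $R\rtimes R^\times$ by
\[t_{\ell_h^0},\,t_{\ell_h^1}\mapsto\begin{pmatrix}1+x_h&0\\0&1\end{pmatrix},\qquad t_{q^0},\,t_{q^1}\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\]
sending the other generators to $1$. The Magnus expansion gives
\[\rho(g)=\begin{pmatrix}\alpha(g)&\beta(g)\\0&1\end{pmatrix},\qquad\alpha=\prod_h(1+x_h)^{\alpha_h},\qquad\beta=\sum_J\beta_Jx_J.\]

We check the hypotheses of Lemma~\ref{L:lift}. The images of the generators have square $1$. An element $\rho(g)$ commutes with $\rho(t_{q^0})=\rho(t_{q^1})$ if $\alpha(g)=1$. This holds for $g=s_{q^0},s_{q^1}$, because the colour condition makes each $\alpha_h(g)$ a sum of two equal terms. It commutes with $\rho(t_{\ell_h^0})=\rho(t_{\ell_h^1})$ if $x_h\beta(g)=0$, that is, if $\beta_J(g)=0$ whenever $h\notin J$. This holds for $g=s_{\ell_h^0},s_{\ell_h^1}$, because then $\beta_J(g)$ is a sum of $2^{|J|+1}$ equal terms.

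Hence $\rho$ cuts out a Galois extension $E/\QQ$ of degree $O_k(1)$. The only finite primes that ramify in $E$ are those of the cube, and they ramify tamely, so $\log d_E\ll_k(\log H)^{1/4}$. For $p\in X_i$, the element $\rho(s_p)$ is a Frobenius at $p$. The matrix
\[\iota=\begin{pmatrix}1&x_{[k]}\\0&1\end{pmatrix}\]
is an iterated commutator of the images of the generators, and it is central. So $\{1\}$ and $\{\iota\}$ are conjugacy classes of $\Gal(E/\QQ)$ of the same size, and \eqref{E:inner} equals
\[\bigl|\PP(\rho(s_p)=1)-\PP(\rho(s_p)=\iota)\bigr|.\]

Put $Q=\exp((2k+2)(\log H)^{1/4})$, which bounds the conductors of the quadratic subfields of $E$. If the $Q$-exceptional character belongs to such a subfield, then the largest prime factor of its conductor occurs in the cube. This happens for a proportion $O(\exp(-L^{11}))$ of the cubes. For the others we apply (A3) at both ends of $X_i$, where $\log x\gg(\log H)^{3/4}$. The main terms cancel, and \eqref{E:inner} is $O_k(\exp(-(\log H)^{1/3}))$. Therefore $|\Sigma|^{2^{k+1}}\ll_k\exp(-L^{11})$, which suffices.
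\end{proof}

We can now prove Stevenhagen's hypothesis in the form that we need.

\begin{proposition}\label{P:uniform}
Fix $k_0\geq1$. Let $M_1$ be a good matrix modulo $2$ whose left kernel $V$ contains $c$ and has dimension at most $k_0$. Then
\[\PP(\calT,\ M\equiv M_1,\ c_d=c)=\PP(\calT,\ M\equiv M_1)\Bigl(\frac1{|V|-1}+O(2^{-k_0})\Bigr)+O_{k_0}(\exp(-L^3/2)),\]
where the first implied constant is absolute.
\end{proposition}
\begin{proof}
Let $1\leq k<k_0$, and let $M_k$ be a matrix modulo $2^k$ with $M_k\one=0$ that reduces to $M_1$. It determines $V_1\supset\cdots\supset V_k$ and $W_k$. We claim that on the event $\{\calT,\ M\equiv M_k\}$, the pairing \eqref{E:pairing} takes all possible values with equal probability, up to an additive error $O_{k_0}(\exp(-L^3))$.

A nontrivial character of the group of pairings is given by a tensor $\sum_{s=1}^mu^s\otimes w^s$. Here $m\geq1$, the $u^s\in V_k$ are independent, and the $w^s\in W_k$ are independent modulo $\one$. Choose integral lifts with $\hat u^sM_k\equiv0$ and $M_k\hat w^s\equiv0\pmod{2^k}$. Since $M\one=0$, the value of the character on our event is the exponential in Proposition~\ref{P:key}, with
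\[C_{i'j'}=\sum_{s=1}^m\hat u^s_{i'}(\hat w^s_{j'}-\hat w^s_{i'}).\]
As $M_1$ is good, \eqref{E:patterns} applies to the $2m$ vectors $u^s,w^s$. So we can choose a high index $i$ at which only $u^1$ is nonzero, a middle index $j$ at which only $w^1$ is nonzero, and $k$ middle indices at which all $2m$ vectors vanish. These indices satisfy the parity hypothesis of Proposition~\ref{P:key}.

We detect the condition $M\equiv M_k$ by averaging over additive characters modulo $2^k$ of the off-diagonal entries. Each such character changes the $C_{i'j'}$ by even integers, so the hypothesis is preserved. The claim now follows from Proposition~\ref{P:key}.

Consider the Markov chain that starts at $V$ and in which $V_{k+1}$ is the left kernel of a uniformly random pairing between $V_k$ and a space of dimension $\dim V_k-1$. We sum the claim over the $\exp(O_{k_0}(L^2))$ matrices $M_k$, for each $k<k_0$. This shows that on the event $\{\calT,\ M\equiv M_1\}$, the sequence $(V_1,\ldots,V_{k_0})$ follows the chain, up to an additive error $O_{k_0}(\exp(-L^3/2))$.

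A random $(m+1)\times m$ matrix over $\FF_2$ has rank $m$ with probability $\prod_{s=2}^{m+1}(1-2^{-s})>\frac12$. So in the chain, $V_{k_0}$ is a line except with probability at most $2^{1-k_0}$. The chain is invariant under $\GL(V)$, so all $|V|-1$ lines are equally likely. By Lemma~\ref{L:kernel}, if $V_{k_0}$ is a line then it is spanned by $c_d$.
\end{proof}

\begin{proof}[Proof of Theorem A]
It remains to prove \eqref{E:global}. We sum Proposition~\ref{P:uniform} over the $\exp(O(L^2))$ matrices $M_1$. By \eqref{E:gridlocal}, the additive errors are negligible compared with $\PP(\calT,\ c\in V)$. We let $H\to\infty$ and then $k_0\to\infty$. Proposition~\ref{P:rank} gives, uniformly over typical grids,
\begin{equation}\label{E:half}
\PP(c_d=c\mid\calT,\ c\in V)\to\sum_{j\geq0}\frac{2^{-j^2}\eta_\infty\eta_j^{-2}}{2^{j+1}-1}=\frac12\sum_{j\geq0}\frac{2^{-j(j+1)}\eta_\infty}{\eta_j\eta_{j+1}}=\frac12.
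\end{equation}
The terms of the last sum are the limiting probabilities that a random $(m+1)\times m$ matrix over $\FF_2$ has rank $m-j$, so they add up to $1$. This evaluation also appears in \cite{KPconics}, where it is credited to Morgan.

By Lemma~\ref{L:criterion}, a proportion $\frac12+o(1)$ of the locally soluble pairs in each typical grid is soluble. Only $o(\Phi)$ locally soluble pairs lie outside typical grids, so \eqref{E:global} follows from \eqref{E:local}.
\end{proof}

\section{Comparison with earlier methods}\label{S:comparison}

Several ingredients of the proof are Smith's \cite{Smi}: the use of grids, the Markov chain of pairings, and the choice of indices on which the kernel vectors have prescribed patterns. The fields $E$ in Proposition~\ref{P:key} are his governing fields, and $\rho$ is an expansion map in the terminology of \cite{KPconics}.

The difference lies in the passage from these fields to equidistribution. In \cite{Smi,KPconics,KPpell} it is made through reflection principles, which compare cocycles for the quadratic fields at the vertices of a cube. We use instead that every entry of $M$ modulo $2^k$ is a sum of functions of at most $k+1$ primes. All earlier descents are then removed at once by Lemma~\ref{L:box}. The resulting saving $\exp(-L^3)$ is strong enough to let us fix the whole matrix modulo $2^k$. In particular, we can condition on local solubility, even though it has probability only about $2^{-r}$.

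The argument has two limitations. It needs $c$ to take both values on many large indices, so it does not recover the results of \cite{KPconics,KPpell}, which rely on a higher reciprocity law. It also does not give the asymptotic constants in Corollary~\ref{C:all}. For coefficients that are not squarefree, one would have to work with ring class groups of non-maximal orders, and we have not done so.

\end{document}
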